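# A binomial formula for matrix spherical functions and the admissible representations of U(∞), SO(∞), Sp(∞)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathsf G$ be one of the groups $U(\infty)$, $SO(\infty)$, $Sp(\infty)$. A unitary representation of $\mathsf G\times\mathsf G$ is admissible if its restriction to the diagonal is a sum of tensor representations. We classify the irreducible admissible representations. They are indexed by an extreme character of $\mathsf G$ and by finitely many Young diagrams attached to points of the real line. The diagrams are bounded by the orders of the zeros and poles of the character. The main step is a closed formula for the matrix spherical function of lowest degree. The bounds are read off from its Taylor coefficients at the unit element.

## Introduction

Okounkov and Olshanski [OO1] study a character of a classical group through its Taylor expansion at the unit element, the *binomial formula*. Its coefficients are the values of invariant elements of the enveloping algebra. These elements are singled out by their vanishing on small representations, and they are compatible with averaging over a larger group. Here we obtain a similar expansion for matrix-valued spherical functions and apply it to a classification problem for infinite-dimensional groups.

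Let $\mathsf G$ be $U(\infty)$, $SO(\infty)$ or $Sp(\infty)$, and let $K$ be the diagonal of $\mathsf G\times\mathsf G$. Olshanski [O1] introduced the *admissible* representations of $\mathsf G\times \mathsf G$, those whose restriction to $K$ is a sum of tensor representations. The irreducible ones with a $K$-fixed vector are called spherical. They correspond to the extreme characters of $\mathsf G$ and have long been known. Olshanski built many other irreducible admissible representations out of Weil and spinor representations, and conjectured that such constructions give all of them. We prove this for the three groups above, and we give the exact list.

Let us describe the answer for $U(\infty)$. An extreme character has the form $\chi(g)=\det\Phi(g)$, where $\Phi$ is meromorphic in $\mathbb C\setminus\{0\}$ with positive poles and negative zeros. An irreducible admissible representation is given by such a $\Phi$ and by partitions $\Lambda^+(a),\Lambda^-(a)$, $a\in\mathbb R$, almost all empty. Let $m(a)$ be the order of the pole or zero of $\Phi$ at $1+1/a$. The only constraints are
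$$
\begin{aligned}
\ell(\Lambda^+(a))+\ell(\Lambda^-(a))&\le m(a)&&\text{if } a>0\text{ or }a<-1,\\
\Lambda^+(a)_1+\Lambda^-(a)_1&\le m(a)&&\text{if } -1<a<0.
\end{aligned}
$$
This is Theorem 3.1. The answer for the other two groups is Theorem 4.1.

The proof starts by compressing the representation to its tensors of lowest degree. All lower components vanish, and this forces the resulting matrix function to be multiplicative. Comparing first Taylor coefficients then determines it completely (§1). The higher Taylor coefficients give the inner products of certain averaged vectors, and their positivity gives the constraints (§2).

We end with some remarks on earlier work. The tensor representations of $K$ were classified by Kirillov [K] and Olshanski [O1]. The extreme characters were found in [V, E, VK, B1, B2], and [OO2, OO3] derive them from binomial formulas. For the infinite symmetric group, admissible representations were studied by Olshanski [O2] and classified by Okounkov [Ok]. Our parametrization by Young distributions, and the shape of our inequalities, are modelled on that classification. Nessonov [N1, N2] obtained classification theorems for noncompact complex groups such as $GL(\infty,\mathbb C)$. To our knowledge, the nonspherical problem has remained open for the three groups considered here.

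The use of contractions in Lemma 1.2 is Olshanski's semigroup method. The Fock representations of §§3–4 are also essentially his. We describe them from scratch and do not compare our parameters with those of [O1]. What is new is the completeness of the list. The other infinite-dimensional symmetric pairs are not treated.

## §0. Main notation

Until §4 the group is $U=U(\infty)=\bigcup U(n)$. Representations are unitary and continuous on each $U(n)$. Inner products are linear in the first argument.

$V=\ell^2$ has basis $e_1,e_2,\dots$, and $\bar V$ is the conjugate space, with basis $\bar e_i$. A matrix $c$ acts on $\bar V$ by $\bar c$. By $U(I)$ we denote the subgroup fixing all $e_i$ with $i\notin I$. The diagonal matrix with $z$ in position $i$ and $1$ elsewhere is $\delta_i(z)$, and $E_{ij}$ are the matrix units. $S_\mu$ is the Schur functor, and $\ell(\mu)$ is the length of $\mu$.

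A representation $T$ of $U\times U$ on a space $H$ is the same as a pair of representations $\pi(g)=T(g,1)$, $\rho(u)=T(u,u)$ with
$$\rho(u)\pi(g)\rho(u)^{-1}=\pi(ugu^{-1}).$$

Put $V^{p,q}=V^{\otimes p}\otimes\bar V^{\otimes q}$, $d=p+q$, and $\mathfrak S=\mathfrak S_p\times\mathfrak S_q$. The first $p$ *slots* are covariant and the last $q$ are contravariant. A *basis tensor* has a basis vector in each slot. We call $T$ *admissible* if
$$H=\bigoplus_{p,q}H^{p,q},\qquad H^{p,q}=(V^{p,q}\otimes R^{p,q})^{\mathfrak S},\tag{0.1}$$
where $R^{p,q}$ is a unitary $\mathfrak S$-module and $\rho$ acts on the first factor. By [K, O1], this is equivalent to the density of the vectors fixed by some $\rho(U(\{n+1,n+2,\dots\}))$. Moreover, an operator commuting with $\rho$ preserves each $H^{p,q}$ and acts there through an $\mathfrak S$-endomorphism of $R^{p,q}$.

We call $(p,q)$ the *level* and $p-q$ the *charge*. Write
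$$[\xi\otimes r]=|\mathfrak S|^{-1/2}\sum_{\sigma\in\mathfrak S}\sigma\xi\otimes\sigma r.$$
If $\xi$ is a basis tensor with distinct indices, then $r\mapsto[\xi\otimes r]$ is an isometry. The *occupation numbers* $N_i^+$ and $N_i^-$ are the operators on $H$ that count the covariant and the contravariant slots carrying the index $i$. Put $N_i=N_i^++N_i^-$.

Let $\mathcal V$ be the class of functions
$$\Phi(z)=e^{\gamma^+(z-1)+\gamma^-(z^{-1}-1)}\prod_i\frac{(1+\beta_i^+(z-1))(1+\beta_i^-(z^{-1}-1))}{(1-\alpha_i^+(z-1))(1-\alpha_i^-(z^{-1}-1))},\tag{0.2}$$
where all parameters are nonnegative, $\beta_i^\pm\le1$, and the parameters have a finite sum. We use the Edrei–Voiculescu theorem [V, E] (see also [VK, B1, OO2]) in the following form. *Let $\Phi$ be continuous on the unit circle, with $\Phi(1)=1$. The function $\chi(g)=\det\Phi(g)$ is positive definite on $U$ if and only if $\Phi\in\mathcal V$. In that case $\chi(g)=\langle\pi(g)v,v\rangle$ for an irreducible admissible representation with $H^{0,0}=\mathbb Cv$.*

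On the unit circle, $\Phi$ can vanish only at $-1$. For real $a\ne0,-1$, let $m(a)\ge0$ be the order of the pole or zero of $\Phi$ at $1+1/a$. Poles occur for $a(1+a)>0$ and zeros for $a(1+a)<0$. Put $\log\Phi(1+x)=\sum\varphi_kx^k/k$. Then
$$\chi(1+X)=\exp\sum_{k\ge1}\frac{\varphi_k}{k}\operatorname{tr}X^k.\tag{0.3}$$
Expanded in Schur functions of $X$, this is the $n=\infty$ form of the binomial formula [OO1, Theorem 1.1].

Let $\omega$ be the finite, compactly supported atomic measure with
$$\omega(\{0\})=\gamma^+,\qquad\omega(\{-1\})=\gamma^-,\qquad\omega(\{a\})=|a(1+a)|\,m(a)\quad(a\ne0,-1).$$
Then
$$\varphi_{k+1}+\varphi_{k+2}=\int x^k\,\omega(dx),\qquad k\ge0.\tag{0.4}$$
This is checked factor by factor in (0.2). Up to a power of $z$, which does not affect the left side, each rational factor is $(1-a(z-1))^{\mp1}$, and this has $\varphi_k=\pm a^k$.

A *Young distribution* is a function from $\mathbb R$ to partitions whose values are almost all empty. Given two of them, $\Lambda^+$ and $\Lambda^-$, choose $(a_1,\dots,a_d)$ so that each $a$ occurs $|\Lambda^+(a)|$ times in the covariant slots and $|\Lambda^-(a)|$ times in the contravariant slots. The stabilizer of this vector in $\mathfrak S$ is a Young subgroup. Let $R(\Lambda^+,\Lambda^-)$ be the $\mathfrak S$-module induced from the product of the Specht modules of all the $\Lambda^\pm(a)$.

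This module carries commuting self-adjoint operators $\mathsf a_1,\dots,\mathsf a_d$, permuted by $\mathfrak S$, which equal $a_1,\dots,a_d$ on the inducing subspace. It is irreducible under the $\mathsf a_k$ and $\mathfrak S$ together, and as such it determines $\Lambda^\pm$.

Finally, put
$$f^+(z;a)=\frac{z}{1-a(z-1)},\qquad f^-(z;a)=\frac1{1-a(z-1)},$$
and note that $f^+(z^{-1};-1-a)=f^-(z;a)$.

## §1. Binomial formula

In this section we compute the matrix spherical function of lowest level.

**Theorem 1.1 (Binomial formula).** *Let $T$ be irreducible and admissible. All levels of $T$ have the same charge. Let $(p,q)$ be the lowest one, let $P$ be the projection onto $H_0=H^{p,q}$, and put $\Psi(g)=P\pi(g)|_{H_0}$. There are $\Phi\in\mathcal V$ and Young distributions $\Lambda^\pm$ such that $R^{p,q}=R(\Lambda^+,\Lambda^-)$ and*
$$\Psi(g)=\chi(g)\bigotimes_{a}S_{\Lambda^+(a)}\big(f^+(g;a)\big)\otimes S_{\Lambda^-(a)}\big(f^-(g;a)^{\mathsf T}\big)\tag{1.1}$$
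*for all $g$ without the eigenvalue $-1$. The triple $(\Phi,\Lambda^+,\Lambda^-)$ is a complete invariant of $T$.*

*Comment.* Let $r$ be a joint eigenvector of the $\mathsf a_k$, with eigenvalues $a_k$. Formula (1.1) says that $\Psi(g)[\xi\otimes r]$ is $\chi(g)$ times the vector obtained by applying $f^+(g;a_k)$ in each covariant slot $k$ and $f^-(g;a_k)^{\mathsf T}$ in each contravariant slot $k$. Its Taylor expansion is therefore given by (0.3) and
$$f^+(1+X;a)=1+(1+a)\sum_{n\ge1}a^{n-1}X^n,\qquad f^-(1+X;a)=\sum_{n\ge0}a^nX^n.\tag{1.2}$$

The proof occupies the rest of the section. Formula (0.1) defines $\rho(c)$ for every contraction $c$ of $V$.

**Lemma 1.2.** *Let $T$ be admissible, $I$ finite, and $g\in U(I)$. Let $c$ be a contraction such that $c-1$ has finitely many nonzero entries, none of them in a row or column from $I$. Then $\pi(g)$ commutes with $\rho(c)$. It also commutes with $N_j^\pm$ for $j\notin I$, and with $\sum_{i\in I}(N_i^+-N_i^-)$. In particular, it preserves charge.*

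*Proof.* Take a finite unitary dilation of $c$ and move its auxiliary indices to infinity. We get elements $u_n\in U(\mathbb N\setminus I)$ converging weakly to $c$, and then $\rho(u_n)\to\rho(c)$ weakly. This proves the first claim. The second follows from $\rho(\delta_j(t))=t^{N_j^+}\bar t^{\,N_j^-}$ for $|t|\le1$. The third holds because $g$ commutes with the scalar matrices of $U(I)$. ∎

**Lemma 1.3.** *An irreducible admissible $T$ has the following properties.*

(i) *All its levels have the same charge.*

(ii) *There is $\Phi\in\mathcal V$ such that $\langle\pi(g)v,v'\rangle=\chi(g)\langle v,v'\rangle$ whenever $g\in U(I)$ and $v,v'$ are killed by all $N_i$, $i\in I$.*

*Proof.* Property (i) follows from Lemma 1.2 and Schur's lemma.

Let $g_n$ be conjugates of $g$ whose supports go to infinity. If $v,v'$ involve finitely many indices, then $\langle\pi(g_n)v,v'\rangle$ is eventually constant. If they also avoid $I$, this constant is $\langle\pi(g)v,v'\rangle$. So $\pi(g_n)$ has a weak limit. The limit commutes with $\pi$ and $\rho$, so it is a scalar $\chi(g)$, and the identity in (ii) follows by density.

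That identity shows that $\chi$ is central, continuous and positive definite. Let $g,h$ have disjoint supports avoided by a unit vector $v$ that involves finitely many indices. Then
$$\chi(gh)=\lim\langle\pi(g_n)\pi(h)v,v\rangle=\chi(g)\chi(h).$$
So $\chi=\det\Phi$ with $\Phi(z)=\chi(\delta_1(z))$, and $\Phi\in\mathcal V$. ∎

Call an admissible representation *pure* if it satisfies (i) and (ii). Statements 1.4–1.7 assume only that $T$ is pure. We keep the notation $H_0,P,\Psi$, and put $R=R^{p,q}$ and $D_i(z)=\Psi(\delta_i(z))$.

The operator $D_i(z)$ preserves all occupation numbers, by Lemma 1.2 and because $p,q$ are fixed on $H_0$. By (ii), it equals $\Phi(z)$ on the vectors with $N_i=0$.

The next lemma rests on the vanishing of all lower levels.

**Lemma 1.4.** *If $g\in U(I)$, $h\in U(J)$ and $I\cap J=\varnothing$, then $\Psi(hg)=\Psi(h)\Psi(g)$.*

*Proof.* Let $v\in H_0$ be a joint eigenvector of the occupation numbers, and put $N_I^\pm=\sum_{i\in I}N_i^\pm$. The operator $\pi(g)$ changes $N_I^+$ and $N_I^-$ by the same amount and does not change the occupation numbers outside $I$. There is no level below $(p,q)$. Hence
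$$\pi(g)v=\Psi(g)v+v',$$
where all components of $v'$ have larger $N_I^+$ than $v$.

For the same reason, no component of $\pi(h)v$ has smaller $N_J^+$ than $v$. The same is then true of $\pi(hg)v=\pi(g)\pi(h)v$. Now $\pi(h)v'$ is the part of $\pi(hg)v$ on which $N_I^+$ is larger than on $v$. So it lies in levels above $(p,q)$, and $P\pi(h)v'=0$. ∎

**Lemma-Definition 1.5.** *For each slot $k$ and each $z\neq-1$ on the unit circle, there is a bounded operator $A_k(z)$ on $R$ such that*
$$D_j(z)[\xi\otimes r]=\Phi(z)[\xi\otimes A_k(z)r]$$
*for every basis tensor $\xi$ in which $j$ occurs in slot $k$ and nowhere else. We have $A_k(z)^*=A_k(\bar z)$ and $\sigma A_k(z)\sigma^{-1}=A_{\sigma(k)}(z)$. For $k\ne l$, the operators $A_k(z)$ and $A_l(w)$ commute.*

*Proof.* If the indices of $\xi$ are distinct, then $[\xi\otimes R]$ is a joint eigenspace of the occupation numbers. This defines $A_k(z)$. Conjugation by permutation matrices shows that it does not depend on the indices chosen.

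A general $\xi$ is a multiple of $c\xi_0$, where $\xi_0$ has distinct indices and $c$ is a contraction as in Lemma 1.2 with $I=\{j\}$. So the formula holds for $\xi$ as well. The two relations are immediate, and the last claim follows from Lemma 1.4. ∎

For distinct points $z,w$ of the unit circle, put
$$\lambda^+(z,w)=\frac{z(w-1)}{w-z},\qquad\lambda^-(z,w)=\frac{w-1}{w-z}=\overline{\lambda^+(z,w)}.$$
Both functions satisfy $\lambda(z,w)+\lambda(w,z)=1$.

**Proposition 1.6.** *Let $i\ne j$, and let $\xi$ be a basis tensor in which $j$ occurs in slot $k$ and nowhere else. Let $\tau$ be the operator that replaces the index $j$ by $i$. Put $\lambda=\lambda^+(z,w)$ if slot $k$ is covariant, and $\lambda=\lambda^-(z,w)$ otherwise. Then for $w\ne z$, $w\neq-1$,*
$$D_i(z)\,[\tau\xi\otimes(A_k(w)-1+\lambda)r]=\lambda\,\tau D_i(z)\,[\xi\otimes A_k(w)r].\tag{1.3}$$

*Proof.* Put $v=[\xi\otimes r]$, and let $Q$ be the projection onto the subspace $N_j=0$. Put
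$$Z=E_{ij}-E_{ji},\qquad u_\theta=e^{\theta Z},\qquad g_\theta=\delta_i(z)\,u_\theta\,\delta_j(w)\,u_\theta^{-1}.$$
We compute $Q\Psi(g_\theta)v$ to first order in $\theta$ in two ways. The action $\rho$ of $U(\{i,j\})$ on $H_0$ is smooth in the operator norm.

*First way.* Put $v_\theta=\rho(u_\theta)^{-1}v$ and write
$$\pi(\delta_j(w))v_\theta=D_j(w)v_\theta+v'_\theta.$$
All components of $v'_\theta$ have $N_j\ge2$ and $N_i\le d$.

On basis tensors with $N_j=n$ and $N_i\le d$, the operator $Q\rho(u_\theta)$ replaces every $j$ by $i$ and multiplies by a number of modulus at most $|\theta|^n$. Each image has at most $\binom{n+d}{d}$ preimages. So the norm of the operator there is at most $\binom{n+d}d^{1/2}|\theta|^n$. Summing over $n\ge2$ gives $\|Q\rho(u_\theta)v'_\theta\|=O(\theta^2)$.

Since $Q$ commutes with $\pi(\delta_i(z))$ and $QD_j(w)v=0$, we obtain
$$Q\Psi(g_\theta)v=\theta\,D_i(z)\,Q\,[\rho(Z),D_j(w)]\,v+O(\theta^2).$$
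On the subspace $N_j=1$ we have $Q\rho(Z)=\tau$. So the coefficient of $\theta$ is
$$D_i(z)\,\tau\,(D_j(w)-\Phi(w))\,v.$$

*Second way.* Since $z\ne w$, we can diagonalize smoothly:
$$g_\theta=u'_\theta\,\delta_i(z_\theta)\delta_j(w_\theta)\,(u'_\theta)^{-1},$$
with $u'_\theta\in U(\{i,j\})$, $u'_0=1$, $z_0=z$, $w_0=w$. Let $Z'$ be the derivative of $u'_\theta$ at $0$. Comparing the derivatives of the $(i,j)$ entries gives $Z'_{ij}(w-z)=z(w-1)$. Hence $Q\rho(Z')=\lambda\tau$ on the vectors whose single index $j$ is in a slot of the same variance as $k$.

By Lemma 1.4,
$$\Psi(g_\theta)=\rho(u'_\theta)\,D_i(z_\theta)D_j(w_\theta)\,\rho(u'_\theta)^{-1}.$$
We have $QD_i(z_\theta)D_j(w_\theta)v=0$ for all $\theta$, and the $D$'s are strongly continuous. Therefore
$$Q\Psi(g_\theta)v=\theta\lambda\big(\tau D_i(z)D_j(w)v-\Phi(w)D_i(z)\tau v\big)+o(\theta).$$
Equating the two coefficients and dividing by $\Phi(w)$ gives (1.3). ∎

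**Proposition 1.7.** *All the operators $A_k(z)$ commute. For every basis tensor $\xi$ and every $z\ne-1$,*
$$D_i(z)[\xi\otimes r]=\Phi(z)\Big[\xi\otimes\prod_kA_k(z)\,r\Big],\tag{1.4}$$
*where $k$ runs over the slots of $\xi$ that carry the index $i$.*

*Proof.* Apply (1.3) to a tensor with distinct indices, none equal to $i$. We get
$$A_k(z)\,(A_k(w)-1+\lambda)=\lambda A_k(w).\tag{1.5}$$
Thus $A_k(z)A_k(w)=\lambda(w,z)A_k(z)+\lambda(z,w)A_k(w)$, which is symmetric in $z$ and $w$. This proves commutativity.

Formula (1.4) is trivial for $z=1$. Let $z,w\ne\pm1$ be distinct, so that $\lambda\ne0,1$. By (1.5),
$$(\lambda-A_k(z))(A_k(w)-1+\lambda)=\lambda(\lambda-1).$$
So $A_k(w)-1+\lambda$ is invertible, and (1.3) and (1.5) give
$$D_i(z)[\tau\xi\otimes r]=\tau D_i(z)[\xi\otimes A_k(z)r].$$
Formula (1.4) follows by induction on the number of slots that carry $i$. ∎

*Proof of Theorem 1.1.* Lemma 1.4 and formula (1.4) express $\Psi$ through the $A_k(z)$ on diagonal matrices without the eigenvalue $-1$. Equivariance and continuity then determine $\Psi$ everywhere.

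Let $R'\subset R$ be a closed subspace invariant under $\mathfrak S$ and all $A_k(z)$. The corresponding subspace $H_0'\subset H_0$ is invariant under $\rho$ and $\Psi$. The subrepresentation generated by $H_0'$ therefore projects onto $H_0'$ under $P$. Since $T$ is irreducible, $R'=0$ or $R'=R$.

Let $\mathcal A$ be the commutative von Neumann algebra generated by the $A_k(z)$. By the last paragraph, its $\mathfrak S$-invariant elements are scalars. So each $A\in\mathcal A$ is a root of the polynomial $\prod_\sigma(x-\sigma A\sigma^{-1})$, which has scalar coefficients and degree $|\mathfrak S|$. Hence $\mathcal A$ is finite-dimensional, and $\mathfrak S$ is transitive on its minimal projections. It follows that $R$ is induced from a joint eigenspace, on which the stabilizer acts irreducibly.

On this eigenspace, $A_k(z)$ is a continuous scalar function equal to $1$ at $z=1$. Near $1$ put $B=1-1/A_k$. Then (1.5) reads
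$$\lambda(w,z)B(w)=-\lambda(z,w)B(z).$$
So $zB(z)/(z-1)$ is constant for a covariant slot, and $B(z)/(z-1)$ is constant for a contravariant slot. That is, $A_k(z)=f^\pm(z;a_k)$ near $1$ for some number $a_k$. This number is real because $A_k(\bar z)=\overline{A_k(z)}$.

For any $z\ne\pm1$, relation (1.5) with $w$ near $1$ determines $A_k(z)$, and $f^\pm(\,\cdot\,;a_k)$ satisfies the same relation. So $A_k(z)=f^\pm(z;a_k)$ for all $z\ne-1$. This proves $R=R(\Lambda^+,\Lambda^-)$ and (1.1).

The triple was constructed canonically from $T$. Conversely, it determines $PT(g,h)|_{H_0}=\Psi(gh^{-1})\rho(h)$. Since $H_0$ is cyclic, it determines $T$. ∎

**Remark 1.8.** Suppose that an admissible representation of constant charge has lowest level $H_0$, and that $H_0$ and $\Psi$ are as in (1.1). Then $H_0$ generates an irreducible subrepresentation with that triple. Indeed, an operator commuting with this subrepresentation is determined by its restriction to $H_0$. The restriction comes from an $\mathfrak S$-endomorphism of $R$ that commutes with the $\mathsf a_k$, so it is a scalar.

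## §2. Positivity of the Taylor coefficients

We now find which triples can occur. Say that a pair of partitions $(\mu,\nu)$ is *allowed at $a$* if one of the following holds:

- $a=0$ or $a=-1$;
- $a(1+a)>0$ and $\ell(\mu)+\ell(\nu)\le m(a)$;
- $a(1+a)<0$ and $\mu_1+\nu_1\le m(a)$.

**Theorem 2.1.** *In Theorem 1.1, the pair $(\Lambda^+(a),\Lambda^-(a))$ is allowed at $a$ for every $a\in\mathbb R$.*

The Specht module of $\mu$ contains a nonzero vector antisymmetric in $\ell(\mu)$ letters, and a nonzero vector symmetric in $\mu_1$ letters. Also $\omega(\{a\})=|a(1+a)|m(a)$ for $a\neq 0,-1$. So the theorem reduces to the next claim, with $\varepsilon=-\operatorname{sgn}(a(1+a))$.

**Proposition 2.2.** *Let $T$ be pure, and let $r\in R$ be a unit vector with $A_k(z)r=f^\pm(z;a_k)r$ for all $k$. Let $C^+$ and $C^-$ be sets of covariant and contravariant slots with $a_k=a$ for all $k\in C^+\cup C^-$. Suppose that $r$ is symmetric ($\varepsilon=1$) or antisymmetric ($\varepsilon=-1$) under $\mathfrak S(C^+)\times\mathfrak S(C^-)$. Then*
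$$\omega(\{a\})+\varepsilon\,(|C^+|+|C^-|)\,a(1+a)\ge0.$$

*Proof.* Let $\xi$ carry the index $k$ in slot $k$, for $k=1,\dots,d$, and put $v=[\xi\otimes r]$. Put $s=d+1$ and $t=d+2$.

By (1.4), the slotwise form of (1.1) holds for $v$ and for its images under permutation matrices. Their matrix elements are thus analytic near the unit element of each $U(n)$. A vector whose diagonal matrix element is smooth near the unit element is a smooth vector [Ne, Theorem 7.2]. So the enveloping algebra acts on these vectors through $\pi$. A matrix element of a product of matrix units $E^{(1)}\cdots E^{(n)}$ is the coefficient of $x_1\cdots x_n$ in the holomorphic continuation of the corresponding matrix element of $\Psi$, evaluated at
$$(1+x_1E^{(1)})\cdots(1+x_nE^{(n)}).$$

For a tuple $\mathbf j=(j_1,\dots,j_n)$ of distinct indices greater than $t$, put
$$u(\mathbf j)=\pi(E_{j_nt})\,\pi(E_{j_{n-1}j_n})\cdots\pi(E_{sj_1})\,v.$$
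For $n=0$ this means $\pi(E_{st})v$. Let $\mathbf j,\mathbf j'$ be disjoint tuples of lengths $n,n'$, and let $k\in C^+$, $l\in C^-$. We claim that
$$\langle\rho(\sigma)u(\mathbf j),u(\mathbf j')\rangle=\begin{cases}\int x^{n+n'}\omega(dx),&\sigma=1,\\ a^{n+n'}a(1+a),&\sigma=(k\,s)\ \text{ or }\ \sigma=(l\,t),\\ 0,&\sigma=(k\,s)(l\,t).\end{cases}\tag{2.1}$$

The left side is the coefficient of the product of all the variables in $\langle\Psi(1+X)\rho(\sigma)v,v\rangle$, where $1+X=(1+Y')(1+Y)$. Here $Y$ and $Y'$ are the adjacency matrices of the paths
$$\sigma(s)\to j_1\to\dots\to j_n\to\sigma(t)\qquad\text{and}\qquad t\to j'_{n'}\to\dots\to j'_1\to s,$$
with a separate variable on each edge. The order of the factors in $u(\mathbf j)$ was chosen so that no products of edges arise within either path.

The matrix $Y'Y$ vanishes unless $\sigma(s)=s$. In that case it is one extra edge, a shortcut that bypasses $s$ and carries the product of the two variables adjacent to $s$. Put $L=n+n'+2$. We use (0.3) and (1.2).

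*Case $\sigma=1$.* The paths form a cycle that avoids the indices of $v$, so only $\chi$ contributes. The cycle has length $L$, or $L-1$ if the shortcut is used. The coefficient is $\varphi_L+\varphi_{L-1}$, and (0.4) applies.

In the other cases the graph has no cycles, so $\chi(1+X)=1$.

*Case $\sigma=(k\,s)$.* There is one path of length $L$ from $k$ to $s$, and no shortcut. The vector $\rho(\sigma)v$ carries $s$ in slot $k$, and $1+X$ does not affect its other slots. The matrix element is the $(k,s)$ entry of $f^+(1+X;a)$. The coefficient is $(1+a)a^{L-1}$.

*Case $\sigma=(l\,t)$.* There is one path of length $L$ from $t$ to $l$, with a shortcut. The matrix element is the $(t,l)$ entry of $f^-(1+X;a)$. The coefficient is $a^L+a^{L-1}$.

*Case $\sigma=(k\,s)(l\,t)$.* The paths from $k$ to $l$ and from $t$ to $s$ are disjoint. No covariant slot of $\Psi(1+X)\rho(\sigma)v$ can then carry the index $k$, so the matrix element is zero. This proves (2.1).

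Next we average. Let $h(x)=\sum h_nx^n$ be a real polynomial. For each $n\le\deg h$ choose $N$ tuples of length $n$, all the chosen tuples being pairwise disjoint. Let $u_n$ be the mean of the $N$ vectors $u(\mathbf j)$ of length $n$, and put $u=\sum h_nu_n$.

The norm of $u(\mathbf j)$ depends only on the length of $\mathbf j$. So the terms with $\mathbf j=\mathbf j'\ne\varnothing$, which (2.1) does not cover, contribute $O(1/N)$ to $\langle\rho(\sigma)u,u\rangle$.

Like $v$, the vector $u$ is symmetric or antisymmetric under $\rho(\mathfrak S(C^+)\times\mathfrak S(C^-))$. Put
$$\Pi=\Big(1+\varepsilon\sum_{k\in C^+}\rho((k\,s))\Big)\Big(1+\varepsilon\sum_{l\in C^-}\rho((l\,t))\Big).$$
Then $\Pi u$ is a positive multiple of the orthogonal projection of $u$ onto the vectors of the same symmetry type for $\mathfrak S(C^+\cup\{s\})\times\mathfrak S(C^-\cup\{t\})$. Hence $\langle\Pi u,u\rangle\ge0$. Letting $N\to\infty$ and using (2.1), we get
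$$\int h(x)^2\,\omega(dx)+\varepsilon\,(|C^+|+|C^-|)\,a(1+a)\,h(a)^2\ge0.$$
Take $h(x)=(1-\eta(x-a)^2)^n$ with $\eta>0$ small, and let $n\to\infty$. Since $\omega$ is finite with compact support, the integral tends to $\omega(\{a\})$. ∎

## §3. Classification for the unitary group

**Theorem 3.1.** *The correspondence of Theorem 1.1 is a bijection between*

- *the equivalence classes of irreducible admissible representations of $U(\infty)\times U(\infty)$, and*
- *the triples $(\Phi,\Lambda^+,\Lambda^-)$ such that $\Phi\in\mathcal V$ and $(\Lambda^+(a),\Lambda^-(a))$ is allowed at every $a\in\mathbb R$.*

*Each such representation is contained in a finite tensor product of a spherical representation, tensor representations, and the Fock representations defined below.*

By Theorems 1.1 and 2.1, only existence remains to be proved. We first treat diagrams supported at a single point.

**Proposition 3.2.** *Let $(\mu,\nu)$ be allowed at $a$. There is an irreducible admissible representation with $\Lambda^+(a)=\mu$, $\Lambda^-(a)=\nu$, all other diagrams empty, and with function $\Phi_a$ given by*
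$$\Phi_a(z)=\begin{cases}1,&a=0,-1,\\ (1-a(z-1))^{-m(a)},&a>0,\\ (1-a(z-1))^{m(a)},&-1<a<0,\\ (1+(1+a)(z^{-1}-1))^{-m(a)},&a<-1.\end{cases}$$

*Proof.* For $a=0,-1$ take $H=S_\mu V\otimes S_\nu\bar V$ with the natural $\rho$. Let $\pi$ act on the first factor only if $a=0$, and on the second factor only if $a=-1$.

Let $a>0$ or $-1<a<0$, and put $M=m(a)$. Let $\mathcal F$ be the Fock space over
$$(V\otimes\mathbb C^M)\oplus(\bar V\otimes\overline{\mathbb C^M}),$$
bosonic if $a>0$ and fermionic if $a<0$. Denote the annihilation operators of the two summands by $b_{ik}$ and $c_{ik}$. The natural action of $U$ defines $\rho$, and it commutes with the natural action of $U(M)$.

Let $\Gamma(g)$ be the natural action of $g$ on the $b$-modes alone. Choose the real number $\vartheta$ so that the unitary operator
$$W_n=\exp\Big(\vartheta\sum_{i\le n,\;k\le M}(b_{ik}^*c_{ik}^*-c_{ik}b_{ik})\Big)$$
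conjugates $b_{ik}$, for $i\le n$, to
$$\psi_{ik}=\sqrt{1+a}\;b_{ik}+\sqrt{|a|}\;c_{ik}^*.$$
For $g\in U(n)$ put $\pi(g)=W_n\Gamma(g)W_n^{-1}$. This does not depend on $n$. The operator $W_n$ commutes with $\rho(U(n))$ and with $U(M)$. So $(\pi,\rho)$ is an admissible representation commuting with $U(M)$.

In the vacuum, the variables $\psi_{ik}^*\psi_{ik}$ are independent with mean $|a|$. They are geometric for bosons and Bernoulli for fermions. Hence property (ii) holds with $\Phi=\Phi_a$.

In the bosonic case the level $(p,q)$ of $\mathcal F$ is
$$\bigoplus_{|\tilde\mu|=p,\;|\tilde\nu|=q}S_{\tilde\mu}V\otimes S_{\tilde\nu}\bar V\otimes\big(S_{\tilde\mu}\mathbb C^M\otimes S_{\tilde\nu}\overline{\mathbb C^M}\big).$$
Since $\ell(\mu)+\ell(\nu)\le M$, there is an irreducible $U(M)$-module with highest weight $(\mu_1,\mu_2,\dots,-\nu_2,-\nu_1)$. It occurs in the bracket only if $\tilde\mu\supset\mu$, $\tilde\nu\supset\nu$ and $p-q=|\mu|-|\nu|$. It occurs exactly once when $(\tilde\mu,\tilde\nu)=(\mu,\nu)$. In the fermionic case the same holds with the diagrams transposed on the $U(M)$ side, and the condition becomes $\mu_1+\nu_1\le M$.

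The multiplicity space of this $U(M)$-module is therefore an admissible representation with lowest level $S_\mu V\otimes S_\nu\bar V$. This level is irreducible under $\rho$. So it generates an irreducible subrepresentation, to which Theorem 1.1 applies.

To find the $\mathsf a_k$, we compute the first Taylor coefficient. The level-preserving part of $\pi(E_{ii})=\sum_k\psi_{ik}^*\psi_{ik}$ is
$$M|a|+(1+a)N_i^++aN_i^-.$$
Comparison with (1.2) gives $\mathsf a_k=a$ for all $k$.

Finally, let $a<-1$. Take the representation built for the point $-1-a>0$, the pair $(\nu,\mu)$ and $M=m(a)$. Compose it with $(g,h)\mapsto(\bar g,\bar h)$, and use $f^+(z^{-1};-1-a)=f^-(z;a)$. ∎

*Proof of Theorem 3.1.* Let $a$ run over the finite set where $\Lambda^+$ or $\Lambda^-$ is nonempty. The function $\Phi/\prod_a\Phi_a$ is obtained from (0.2) by deleting some factors and multiplying by a power of $z$. So it lies in $\mathcal V$.

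Take the tensor product of its spherical representation with the representations of Proposition 3.2. Levels add under tensor products. Thus the lowest level of the product is the product of the lowest levels, and its function $\Psi$ is (1.1). Remark 1.8 completes the proof. ∎

## §4. Classification for the orthogonal and symplectic groups

Let $\mathbb V=V\oplus\bar V$ carry the symmetric or skew-symmetric form that pairs $e_i$ with $\bar e_i$. It is the standard representation of $\mathsf G=SO(\infty)=\bigcup SO(2n)$ or of $\mathsf G=Sp(\infty)=\bigcup Sp(n)$. The group $\mathsf G$ contains $U$, and every element of $\mathsf G$ is conjugate to a diagonal element of $U$.

A representation of $\mathsf G\times\mathsf G$ is admissible if
$$H=\bigoplus_d(\mathbb V^{\otimes d}\otimes R^d)^{\mathfrak S_d}.$$
The facts from [K, O1] quoted after (0.1) hold here as well.

Let $\Phi\in\mathcal V$ satisfy $\Phi(z)=\Phi(z^{-1})$. Then $m(a)=m(-1-a)$, and the order $M=m(-1/2)$ of the zero at $-1$ is even. For $g\in\mathsf G$ with eigenvalues $z_i^{\pm1}$, put $\chi(g)=\prod\Phi(z_i)$.

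**Theorem 4.1.** *The equivalence classes of irreducible admissible representations of $\mathsf G\times\mathsf G$ are in bijection with the pairs $(\Phi,\Lambda)$ such that:*

(a) *$\Phi\in\mathcal V$ and $\Phi(z)=\Phi(z^{-1})$;*

(b) *$\Lambda$ is a Young distribution, and $(\Lambda(a),\Lambda(-1-a))$ is allowed at every $a\ne-1/2$;*

(c) *the partition $\kappa=\Lambda(-1/2)$ satisfies $\kappa_1+\kappa_2\le M$ for $SO(\infty)$, and $2\kappa_1\le M$ for $Sp(\infty)$.*

*The lowest level is $\bigotimes_aS_{\Lambda(a)}\mathbb V$, and for $g$ without the eigenvalue $-1$,*
$$\Psi(g)=\chi(g)\bigotimes_aS_{\Lambda(a)}\big(f^+(g;a)\big).\tag{4.1}$$

*Proof. Step 1: the formula.* Let $T$ be irreducible with lowest level $d$, and put $R=R^d$. The weak limit in the proof of Lemma 1.3 commutes with all of $T$, so property (ii) holds.

Restrict $T$ to $U\times U$ and split it by charge. For $p+q=d$, the part of charge $p-q$ is pure, its lowest level is $(p,q)$, and $R^{p,q}=R$. So statements 1.4–1.7 apply however we declare the slots covariant or contravariant.

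There is an element of $\mathsf G$ that interchanges the lines of $e_i$ and $\bar e_i$ and fixes the other basis vectors in use. (For $SO(\infty)$ it must also flip one unused index.) It conjugates $\delta_i(z)$ to $\delta_i(z^{-1})$. This proves (a). It also shows that $A_k(z)$ does not depend on the variance of the other slots, and becomes $A_k(z^{-1})$ when the variance of slot $k$ changes.

Thus $\Psi$ is expressed through the operators $A_k(z)$ of the purely covariant case. The proof of Theorem 1.1 now applies with $\mathfrak S=\mathfrak S_d$. It gives (4.1) and shows that $(\Phi,\Lambda)$ is a complete invariant.

*Step 2: necessity.* For $a\ne-1/2$, declare the slots with parameter $a$ covariant and those with parameter $-1-a$ contravariant. Since $f^+(z^{-1};-1-a)=f^-(z;a)$, Proposition 2.2 gives (b).

The Specht module of $\kappa$ has a nonzero vector symmetric in $\kappa_1$ letters and in $\kappa_2$ other letters. Declare the first set covariant and the second contravariant. Proposition 2.2 gives $\kappa_1+\kappa_2\le M$.

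For $Sp(\infty)$ we need more. Put $n=\kappa_1$, and take a joint eigenvector $r$ symmetric in $n$ slots with parameter $-1/2$. Form $v$ by putting $e_1$ in these slots, and $v'$ by putting $\bar e_1$ in them. In the remaining slots of both, put the same distinct indices greater than $1$.

For $g\in Sp(1)=SU(2)$ we have $f^+(g;-1/2)=2(1+g)/(2+\operatorname{tr}g)$. Therefore
$$\langle\pi(g)v,v'\rangle=\mathrm{const}\cdot\chi(g)\Big(\frac{g_{21}}{2+\operatorname{tr}g}\Big)^n,\qquad\mathrm{const}\ne0.$$
As in §2, the vectors $v,v'$ are smooth, so this function is smooth on all of $SU(2)$. In coordinates $g=-e^X$, $X\in\mathbb R^3$, its leading homogeneous term at $X=0$ is a nonzero multiple of
$$(X_2+iX_3)^n\,|X|^{M-2n}.$$
By Taylor's theorem, this must be a polynomial. Since $|X|^2$ does not divide $(X_2+iX_3)^n$, we get $2n\le M$.

*Step 3: existence at the point $-1/2$.* Let $W=\mathbb C^M$ carry a form of the same symmetry as that of $\mathbb V$. Let $G'$ be its compact group, $O(M)$ or $Sp(M/2)$. Then $\mathbb V\otimes W$ has a real form $\mathbb E$ invariant under $\mathsf G\times G'$. The fermionic Fock space over $\mathbb V\otimes W$ carries the natural actions $\rho$ of $\mathsf G$ and of $G'$.

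The operators $b(x)+b(x)^*$, $x\in\mathbb E$, generate a Clifford algebra and so define a spinor representation. The matrix $\delta_1(e^{i\theta})$ rotates $M$ planes of $\mathbb E$ by the angle $\theta$, and $M$ is even. Hence the spinor representation restricts to a representation $\pi$ of $\mathsf G$. The pair $(\pi,\rho)$ is admissible and commutes with $G'$. Its function $\Phi$ is
$$\cos^M(\theta/2)=\Big(\frac{2+z+z^{-1}}4\Big)^{M/2},\qquad z=e^{i\theta}.$$

The Fock space is $\bigoplus_{\tilde\kappa}S_{\tilde\kappa}\mathbb V\otimes S_{\tilde\kappa'}W$, where the prime denotes transposition. We use Weyl's theory of traceless tensors [W]. Condition (c) says exactly that the traceless part of $S_{\kappa'}W$ is nonzero. This part is then an irreducible $G'$-module. It occurs once in $S_{\kappa'}W$, and in no other $S_{\tilde\kappa'}W$ with $|\tilde\kappa|\le|\kappa|$.

Its multiplicity space thus has lowest level $S_\kappa\mathbb V$, which generates an irreducible subrepresentation. For $Z$ in the Lie algebra of $\mathsf G$, the level-preserving part of $\pi(Z)$ is $\frac12\rho(Z)$. By Step 1 and (1.2), all slots have parameter $-1/2$.

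*Step 4: existence in general.* Put
$$\Phi_1(z)=e^{\gamma^+(z-1)}\prod_{a>0}(1-a(z-1))^{-m(a)}\prod_{-1/2<a<0}(1-a(z-1))^{m(a)}.$$
Then $\Phi_1\in\mathcal V$ and
$$\Phi(z)=\Phi_1(z)\,\Phi_1(z^{-1})\Big(\frac{2+z+z^{-1}}4\Big)^{M/2}.$$
Indeed, the quotient of the two sides has the form $z^ke^{\gamma(z^{-1}-1)}$ and is invariant under $z\mapsto z^{-1}$.

For $a>-1/2$ put $\Lambda^+(a)=\Lambda(a)$ and $\Lambda^-(a)=\Lambda(-1-a)$, and let the other diagrams be empty. By (b) and Theorem 3.1, the triple $(\Phi_1,\Lambda^+,\Lambda^-)$ defines a representation for the group $U(\infty)$ of the space $\mathbb V$. Restrict it to $\mathsf G\times\mathsf G$. Since $\bar{\mathbb V}\cong\mathbb V$, the level $(p,q)$ becomes the level $p+q$. A contravariant slot with parameter $a$ becomes a slot with parameter $-1-a$.

The tensor product of this restriction with the representation of Step 3 has the lowest level and the function $\Psi$ given in (4.1). As in Remark 1.8, that level generates the required irreducible representation. ∎

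## References

[B1] R. P. Boyer, *Infinite traces of AF-algebras and characters of $U(\infty)$*, J. Operator Theory 9 (1983).

[B2] R. P. Boyer, *Characters and factor representations of the infinite dimensional classical groups*, J. Operator Theory 28 (1992).

[E] A. Edrei, *On the generating function of a doubly infinite, totally positive sequence*, Trans. Amer. Math. Soc. 74 (1953).

[K] A. A. Kirillov, *Representations of the infinite-dimensional unitary group*, Soviet Math. Dokl. 14 (1973).

[Ne] K.-H. Neeb, *On differentiable vectors for representations of infinite dimensional Lie groups*, J. Funct. Anal. 259 (2010).

[N1] N. I. Nessonov, *A complete classification of the representations of $GL(\infty)$ containing the identity representation of the unitary subgroup*, Math. USSR Sbornik 58 (1987).

[N2] N. I. Nessonov, *A complete classification of the admissible representations of infinite-dimensional classical matrix groups*, I, II, Mat. Fiz. Anal. Geom. 8 (2001), 9 (2002).

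[Ok] A. Okounkov, *Thoma's theorem and representations of the infinite bisymmetric group*, Funct. Anal. Appl. 28 (1994).

[OO1] A. Okounkov and G. Olshanski, *Shifted Schur functions II. Binomial formula for characters of classical groups and applications*, Amer. Math. Soc. Transl. Ser. 2, vol. 181 (1998).

[OO2] A. Okounkov and G. Olshanski, *Asymptotics of Jack polynomials as the number of variables goes to infinity*, Internat. Math. Res. Notices (1998), no. 13.

[OO3] A. Okounkov and G. Olshanski, *Limits of BC-type orthogonal polynomials as the number of variables goes to infinity*, Contemp. Math. 417 (2006).

[O1] G. Olshanski, *Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R. Howe*, in: Representation of Lie Groups and Related Topics, Gordon and Breach, 1990.

[O2] G. Olshanski, *Unitary representations of $(G,K)$-pairs connected with the infinite symmetric group $S(\infty)$*, Leningrad Math. J. 1 (1990).

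[VK] A. M. Vershik and S. V. Kerov, *Characters and factor representations of the infinite unitary group*, Soviet Math. Dokl. 26 (1982).

[V] D. Voiculescu, *Représentations factorielles de type $\mathrm{II}_1$ de $U(\infty)$*, J. Math. Pures Appl. 55 (1976).

[W] H. Weyl, *The Classical Groups*, Princeton University Press, 1939.
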